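# The Nelson Hamiltonian and its Asymptotic Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic completeness is in general stronger than unitarity of the scattering matrix, which says nothing about states that are never reached in a collision. We show that the two properties are equivalent for the Nelson model. For any number of nonrelativistic particles, massive or massless bosons and every nonzero coupling constant, the incoming and outgoing fields exist on the whole Hilbert space and together act irreducibly. Moreover, no outgoing channel is orthogonal to an incoming one. The proof reconstructs the particle observables from the scattering of coherent waves of high frequency. There is no ultraviolet cutoff, no infrared cutoff and no restriction on the energy.

## 1 Introduction

This article is about the large-time behaviour of nonrelativistic particles that are linearly coupled to a relativistic Bose field. Nelson [18] constructed a Hamiltonian for this system by subtracting a divergent energy, and asked for a direct description of it. Griesemer and Wünsch [12] analysed its form domain. The operator and its domain were then described by interior-boundary conditions, by Lampart and Schmidt [16] for massive bosons and by Schmidt [21] for massless ones. The next question is whether the dynamics has the particle interpretation for which the model was designed. Does every state dissolve into dressed particles and free bosons? This is the problem of *asymptotic completeness*.

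For confined particles and massive bosons the answer is positive [5, 1], as it is for the weakly coupled massless spin-boson model [6]. Much less is known for particles that move freely. Fröhlich, Griesemer and Schlein [11] treated one particle at small coupling and low energy, with ultraviolet and infrared cutoffs. Dybalski and Møller [8] allowed any coupling in the massive model with ultraviolet cutoff, but only energies below the two-boson threshold. Without an infrared cutoff, scattering states of the massless model have been constructed at small coupling [19, 2]. For massless fields, the construction of the asymptotic fields in [10, 13] already uses an energy bound that keeps nonrelativistic particles slower than light.

Completeness could fail in two ways. A collision could end in a state without particle interpretation, so that the scattering matrix is not unitary. Or such states could form a sector that no collision reaches. The second possibility is not excluded by general principles, since adding a decoupled sector to a theory does not change its scattering matrix.

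We exclude it for the Nelson model, at all energies and all nonzero couplings. The incoming and outgoing fields together generate all bounded operators, and every outgoing channel is reached from every incoming one. Completeness of the whole theory therefore follows once the collisions in a single incoming channel conserve probability. We also obtain that scattering does not conserve the parity of the number of bosons. We do not prove unitarity of the scattering matrix, so completeness itself is not settled here.

The idea of the proof is as follows. A coherent incoming wave acts on the particles as a potential that solves the free field equation. The Fourier transform of such a potential lives on the mass shell, so it probes very little directly. However, a wave with frequency and amplitude of order $\nu\to\infty$ acts through its averaged intensity. The Fourier transforms of these intensities fill the spacelike region. A second averaging, applied to potentials with spacelike spectrum, yields potentials that are localised in space and time, and these detect the particles.

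The averaging mechanism is the ponderomotive effect familiar from Kapitza's pendulum. For Schrödinger operators it has been studied as a homogenisation problem, see e.g. [7, 22]. Two further difficulties arise here. The domain of the Hamiltonian contains no nonzero vector of finite kinetic energy [12, 16, 21], so the usual correctors are not available. And massless waves decay only like $1/|t|$, while the particles are not known a priori to stay away from the wave front.

## 2 The Model

We consider $M$ identical particles, with Hilbert space
$$\mathcal H=L^2_{\rm s/a}(\mathbb R^{3M})\otimes\mathcal F .$$
The first factor consists either of the symmetric or of the antisymmetric functions, and $\mathcal F$ is the bosonic Fock space over $L^2(\mathbb R^3)$. Let
$$\omega(k)=\sqrt{k^2+m^2},\qquad v=g\,\omega^{-1/2},\qquad \Omega=\mathrm d\Gamma(\omega),\qquad L=p^2+\Omega,$$
where $p=(p_1,\dots,p_M)$ and $p_j=-i\nabla_{x_j}$. We write $\varphi(h)=a(h)+a^*(h)$, $W(h)=e^{i\varphi(h)}$ and $h_j(k)=e^{-ikx_j}h(k)$. Let $V$ be a bounded real symmetric function on $\mathbb R^{3M}$. For suitable constants $E_\Lambda$, the operators
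$$L+V+\sum_{j}\varphi\big((1_{|k|\le\Lambda}v)_j\big)+E_\Lambda$$
converge in the norm resolvent sense to the Nelson Hamiltonian $H$ [18, 12, 17]. We choose the constants so that $H\ge1$, and put $\Psi_t=e^{-itH}\Psi$. A vector has *bounded energy* if its spectral support with respect to $H$ is compact.

We use Nelson's description of the quadratic form. For $K\ge1$ large enough, set
$$d=1_{|k|>K}\frac{v}{k^2+\omega},\qquad B=k\,d,\qquad U=\exp\Big(-i\sum_j\varphi(id_j)\Big).$$
Then $\tilde H=UHU^*$ has form domain $\mathcal Q=D(L^{1/2})$, and on this domain
$$\tilde H=L+T+T',\tag{2.1}$$
$$T=\sum_j\Big(2p_j\cdot a(B_j)+2a^*(B_j)\cdot p_j+a(B_j)^2+a^*(B_j)^2+2a^*(B_j)\cdot a(B_j)\Big).$$
The operator $T'$ is symmetric, bounded from $\mathcal Q$ to $\mathcal H$, and commutes with functions of $x$. It consists of $V$, a constant, the coupling to the modes $|k|\le K$ and a pair potential.

For $m>0$ this is proved in [18], and for $M=1$ and $m\ge0$ in [12, Sect. 2 and Thm. 3.3]. The latter proof applies to each summand of $T$ separately. The only additional term for $M>1$ is the pair potential, which belongs to $L^3(\mathbb R^3)$ because its Fourier transform is bounded and $O(|k|^{-3})$.

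Note that $|B(k)|\lesssim|k|^{-3/2}$. We will need the estimates
$$\|a(h)\Psi\|\le\|\omega^{-1/2}h\|\,\|\Omega^{1/2}\Psi\|,\qquad
|\langle\Phi,a(h)a(h')\Psi\rangle|\lesssim\|\omega^{-2/5}h\|\,\|\omega^{-1/10}h'\|\,\|\Phi\|_{\mathcal Q}\|\Psi\|_{\mathcal Q},\tag{2.2}$$
the second one for $h,h'$ supported in $|k|>K$. To see it, let $N\le\Omega$ count the bosons with $|k|>K$, insert $(N+1)^{1/2}(N+1)^{-1/2}$ next to $\Phi$, and use the Cauchy–Schwarz inequality with $\omega(k)^{4/5}\omega(k')^{1/5}\le\omega(k)+\omega(k')$.

The operator $U$ commutes with functions of $x$, and it changes $\varphi(h)$ only by the bounded function $-2\sum_j\mathrm{Re}\langle d_j,h\rangle$. Hence, for $f$ in $\mathfrak h:=C_c^\infty(\mathbb R^3\setminus\{0\})$,
$$\|\varphi(h)H^{-1/2}\|\lesssim\|h\|+\|\omega^{-1/2}h\|,\qquad \sup_t\|H^{1/2}W(e^{-it\omega}f)H^{-1/2}\|<\infty.\tag{2.3}$$

Next we introduce external potentials. For a function $F$ on $\mathbb R^3$ let $\rho(F)=\sum_jF(x_j)$. For a bounded continuous function $u(t,y)$ on $\mathbb R^4$ define
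$$J_t(u)=e^{itH}\rho(u(t,\cdot))e^{-itH},\qquad i\partial_tY_u(t,s)=J_t(u)Y_u(t,s),\qquad Y_u(s,s)=1 .$$
We write $S[u]=Y_u(\infty,-\infty)$ whenever the strong limit exists. Let $\mathcal L$ be the space of those $u$ for which the norm $\int\sup_y|u(t,y)|\,dt$ is finite. On $\mathcal L$, the Dyson series shows that $S[u]$ exists and is a norm continuous, entire function of $u$.

A wave function $f$ defines a real solution of the free field equation,
$$u_f(t,y)=-2\,\mathrm{Im}\int v(k)f(k)e^{i(ky-\omega t)}\,dk .$$
If $f$ decays rapidly and $f,\omega^{-1/2}f\in L^2$, then $W_t(f)=e^{itH}W(e^{-it\omega}f)e^{-itH}$ satisfies
$$W_t(f)-W_s(f)=i\int_s^tW_{t'}(f)J_{t'}(u_f)\,dt',\qquad\text{so that}\qquad W_t(f)^*W_s(f)=Y_{u_f}(t,s).\tag{2.4}$$
With an ultraviolet cutoff this follows from $W(f)^*a(h)W(f)=a(h)+i\langle h,f\rangle$. The integral identity survives the removal of the cutoff because $vf\in L^1$.

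Finally, put $\langle s\rangle=(1+s^2)^{1/2}$ and $\tau=|y|-|t|$. For $f\in\mathfrak h$, stationary phase and Kirchhoff's formula give, respectively,
$$|u_f|\lesssim\langle t\rangle^{-3/2}\quad(m>0),\qquad |u_f|\le C_n\langle t\rangle^{-1}\langle\tau\rangle^{-n}\ \text{ for all }n\quad(m=0).\tag{2.5}$$

## 3 Assumptions and Theorems

We assume only that $M\ge1$, $m\ge0$ and $g\in\mathbb R\setminus\{0\}$. The translation invariant case $V=0$ is included.

The first statement provides the asymptotic fields. For $m>0$ it is the classical argument of Høegh-Krohn [14]. Its proof is in Section 4.1.

**Proposition 3.1.** *For every $f\in\mathfrak h$, the strong limits $W_\pm(f)=\lim_{t\to\pm\infty}W_t(f)$ exist on all of $\mathcal H$. They are unitary, satisfy the Weyl relations, and*
$$e^{-itH}W_\pm(f)e^{itH}=W_\pm(e^{-it\omega}f),\qquad W_+(f)^*W_-(f)=S[u_f].$$

The second statement, proved in Section 4.4, recovers the response to any local external potential from these fields.

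**Proposition 3.2.** *For every real $w\in C_c^\infty(\mathbb R^4)$, the operator $S[w]$ belongs to the strongly closed linear span of $\{W_+(f)^*W_-(f):f\in\mathfrak h\}$.*

Let $\mathcal A_\pm$ be the von Neumann algebra generated by the $W_\pm(f)$. We call a nonzero closed subspace of $\mathcal H$ an *outgoing channel* if it is invariant under $\mathcal A_+$ and under all $e^{-itH}$. *Incoming channels* are defined in the same way with $\mathcal A_-$. No particle interpretation is part of this definition. Our main result is the following.

**Theorem 3.3.** *The algebras $\mathcal A_+$ and $\mathcal A_-$ together generate $\mathcal B(\mathcal H)$. Moreover, no outgoing channel is orthogonal to an incoming channel.*

**Corollary 3.4.** *An outgoing channel that contains an incoming channel equals $\mathcal H$, and the same holds with the roles exchanged. In particular, let $\mathcal W_+$ and $\mathcal W_-$ be isometries whose ranges are an outgoing and an incoming channel. Then $\mathcal W_+^*\mathcal W_-$ is unitary if and only if both $\mathcal W_+$ and $\mathcal W_-$ map onto $\mathcal H$.*

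**Corollary 3.5.** *There is no unitary $\Gamma$ with $\Gamma W_\pm(f)\Gamma^*=W_\pm(-f)$ for both signs and all $f\in\mathfrak h$. In particular, whenever the asymptotic fields have number operators $N_\pm$, we have $(-1)^{N_+}\ne(-1)^{N_-}$.*

These three statements are proved in Section 4.5.

**Remark 3.6.** Let $M=1$, $V=0$ and $m>0$. The space $\mathcal H_{\rm bnd}$ of dressed one-particle states is the direct integral, over the total momentum, of the pure point subspaces of the fibre Hamiltonians. It is nonzero [9]. The ranges of the usual wave operators are the closed spans of $\mathcal A_\pm\mathcal H_{\rm bnd}$, which are channels. Corollary 3.4 thus says that *asymptotic completeness is equivalent to unitarity of the scattering matrix*.

Completeness of the outgoing states even follows if the scattering matrix is isometric on the incoming channel built over an arbitrarily small piece of the lowest mass shell. All incoming boson states must be admitted here. The corollary applies in the same way to several particles and to infraparticles, for any spaces of scattering states that are channels. Theorem 3.3 also shows that no block of the scattering matrix between two channels vanishes.

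## 4 Reconstructing the Particles

In Sections 4.1–4.3 we drop the symmetry condition on the particle variables. All the definitions above make sense without it, and the final results restrict to $\mathcal H$. A function of $(t,y)$ with an index $j$, such as $\tau_j$, is evaluated at $y=x_j$. The parameter $\nu$ tends to infinity along the integers, and implicit constants do not depend on $\nu$ or $t$.

### 4.1 The Light Cone: Proof of Proposition 3.1

For $m=0$ we use a solution of the wave equation that has a sign. Let
$$f_0(k)=(4\pi g)^{-1}|k|^{-1/2}e^{-|k|}.$$
Then
$$u_0:=u_{f_0}=-2\,\mathrm{Im}\frac1{|y|^2+(1+it)^2}=\frac{4t}{\langle t-|y|\rangle^2\langle t+|y|\rangle^2}.$$
Put
$$\varphi_t=\varphi(e^{-it\omega}f_0),\qquad \sigma(t,y)=\langle t\rangle^{-1/2}\langle\tau\rangle^{-2}.$$
The function $u_0$ has the sign of $t$, and $\sigma^2\lesssim|u_0|$ for $|t|\ge1$. This leads to smoothness estimates in the sense of Kato [15].

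**Lemma 4.1.** *Let $m=0$. Then, uniformly in $c\in\mathbb R$,*
$$\int\|\sigma_j\Psi_t\|^2dt\lesssim\|H^{1/2}\Psi\|^2,\qquad \int\|\sigma_j\langle\varphi_t+c\rangle^{-5/9}\Psi_t\|^2dt\lesssim\|\Psi\|^2 .\tag{4.1}$$

*Proof.* It suffices to consider $\Psi\in D(H^{1/2})$. By (2.4),
$$\frac d{dt}\Big\langle\Psi_t,\frac{e^{i\lambda\varphi_t}-1}{i\lambda}\Psi_t\Big\rangle=\langle\Psi_t,e^{i\lambda\varphi_t}\rho(u_0)\Psi_t\rangle .$$
Integrate this in $t$. Letting $\lambda\to0$, or integrating against the Fourier transform of $G'$, we obtain
$$\Big[\langle\Psi_t,G(\varphi_t)\Psi_t\rangle\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\langle\Psi_t,G'(\varphi_t)\rho(u_0)\Psi_t\rangle\,dt$$
for $G(s)=s$ and for $G(s)=\int_0^s\langle s'+c\rangle^{-10/9}ds'$. In the second case the Fourier transform of $G'$ is integrable.

The left side is $O(\|H^{1/2}\Psi\|^2)$ in the first case, by (2.3). It is $O(\|\Psi\|^2)$ in the second case, since $G$ is bounded uniformly in $c$. The operators $G'(\varphi_t)\ge0$ and $\rho(u_0)$ commute, so the integrand has a sign on each half-line. This proves (4.1), the contribution of $|t|\le1$ being trivially bounded. ∎

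It will be essential that the second estimate needs no bound on the energy.

*Proof of Proposition 3.1.* For $m>0$ the limits exist in norm, by (2.4) and (2.5). Let $m=0$ and $\Phi,\Psi\in D(H^{1/2})$. We have $|u_f|\lesssim\sigma^2$, and Weyl operators commute with functions of $x$. So (2.4) and (4.1) give
$$|\langle\Phi,(W_t(f)-W_s(f))\Psi\rangle|\lesssim\|H^{1/2}\Phi\|\sum_j\Big(\int_s^t\|\sigma_j\Psi_{t'}\|^2dt'\Big)^{1/2}.$$
Thus $H^{-1/2}W_t(f)\Psi$ is Cauchy as $t\to\pm\infty$. By (2.3), $H^{1/2}W_t(f)\Psi$ is bounded, and therefore $W_t(f)\Psi$ is Cauchy. Convergence extends to $\mathcal H$ by density. The adjoints $W_t(-f)$ converge too, so the limits are unitary. The remaining identities follow from the definitions and (2.4). ∎

### 4.2 Mapping Properties of the Resolvent

We want to show that multiplication by a function of wave number $\nu$ raises the energy to about $\nu^2$. We first need a small gain of regularity over the form domain, which we obtain from difference quotients.

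**Lemma 4.2.** *For $\Psi\in D(\tilde H)$ and $\kappa\ge1$, we have $\|1_{|p|\ge\kappa}\Psi\|_{\mathcal Q}\lesssim\kappa^{-2/5}\|\tilde H\Psi\|$.*

*Proof.* Let $\Theta=e^{ipr}$ with $r\in\mathbb R^{3M}$ and $|r|\le1$. Conjugation by $\Theta$ leaves $L$ unchanged and replaces $B_j$ by $e^{-ikr_j}B_j$. Since
$$\|\omega^{-2/5}(e^{-ikr_j}-1)B\|\lesssim|r|^{2/5},\qquad\|\omega^{-1/10}B\|<\infty,$$
the estimates (2.2) show that $T-\Theta T\Theta^{-1}$ has norm $O(|r|^{2/5})$ from $\mathcal Q$ to its dual $\mathcal Q^*$. The vector $\Xi=(\tilde H-T')\Psi$ lies in $\mathcal H$, and in $\mathcal Q^*$ we have
$$\tilde H(\Theta-1)\Psi=(\Theta-1)\Xi+(T-\Theta T\Theta^{-1})\Theta\Psi+T'(\Theta-1)\Psi .$$
The first and last terms are $O(|r|\,\|\tilde H\Psi\|)$ in $\mathcal Q^*$. As $\tilde H:\mathcal Q\to\mathcal Q^*$ is an isomorphism,
$$\|(\Theta-1)\Psi\|_{\mathcal Q}\lesssim|r|^{2/5}\|\tilde H\Psi\|.$$
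Now square and average over $|r|\le1/\kappa$. The average of $|e^{ipr}-1|^2$ is bounded below on $|p|\ge\kappa$. ∎

Let $F$ be a bounded function on $\mathbb R^3$ with values in an auxiliary Hilbert space $\mathfrak k$. If its Fourier transform is supported in $\nu/2\le|k|\le2\nu$, we set
$$[F]_\nu=\sup_y\Big(|F(y)|_{\mathfrak k}+\nu^{-1}|(\Delta+\nu^2)F(y)|_{\mathfrak k}\Big).$$
Otherwise we set $[F]_\nu=\infty$. The operator $F_j=F(x_j)$ maps $\mathcal H$ to $\mathfrak k\otimes\mathcal H$. From now on,
$$R=(H+\nu)^{-1},\qquad\delta=\tfrac27-\tfrac5{18}>0 .$$

**Lemma 4.3.** *For $\Psi\in D(H)$,*
$$\|(\nu^2R-1)F_j\Psi\|\lesssim\nu^{-2/7}[F]_\nu\|H\Psi\|,\qquad\|H^{5/18}R^2F_j\Psi\|\lesssim\nu^{-3-\delta}[F]_\nu\|H\Psi\|.\tag{4.2}$$

*Proof.* Since $U$ commutes with $F_j$, we may replace $H$ by $\tilde H$. Normalise $[F]_\nu=\|\tilde H\Psi\|=1$. The main step is to prove
$$\|e\|\lesssim\nu^{-2/7},\qquad e:=\big(1-(\nu^2+\nu)R\big)F_j\Psi.\tag{4.3}$$
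Let $X\in\mathfrak k\otimes\mathcal H$ be a unit vector and $\Phi=RX$. Then $\|\Phi\|\le\nu^{-1}$ and $\|\Phi\|_{\mathcal Q}\lesssim\nu^{-1/2}$. We have $\langle X,e\rangle=\langle(\tilde H-\nu^2)\Phi,F_j\Psi\rangle$. Commuting $F_j$ through the form (2.1) turns this into
$$\langle\Phi,F_j\tilde H\Psi\rangle-\langle\Phi,((\Delta+\nu^2)F)_j\Psi\rangle-2i\big\langle\Phi,(\nabla F)_j\cdot\big(p_j+a(B_j)+a^*(B_j)\big)\Psi\big\rangle,$$
where $a^*(B_j)$ is understood to act on the left as $a(B_j)$. The first term is $O(\nu^{-1})$.

Let $F'$ stand for $\nu^{-1}(\Delta+\nu^2)F$ or a component of $\nu^{-1}\nabla F$. These functions are uniformly bounded, the second by Bernstein's inequality, and they have the same Fourier support condition as $F$. Split $B=B^1+B^2+B^3$ according to the regions
$$|k|\le\nu/8,\qquad\nu/8<|k|\le\nu^2,\qquad|k|>\nu^2 .$$
Since $\|\omega^{-1/2}B^3\|\lesssim\nu^{-1}$, the term with $a^*(B^3_j)$ is $O(\nu^{-1/2})$. Every other term has the form $\nu\langle\Phi,F'_j\Xi\rangle$, where $\Xi$ is a component of one of the vectors
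$$\Psi,\quad p_j\Psi,\quad a(B^1_j)\Psi,\quad a^*(B^1_j)\Psi,\quad a(B^2_j+B^3_j)\Psi,\quad a^*(B^2_j)\Psi .$$
They all have norm $O(\log\nu)$.

Let $\kappa=\nu^{4/5}$ and $P=1_{|p_j|\le\kappa}$. Then $\nu\|(1-P)\Phi\|\lesssim\nu^{-3/10}$ and $\nu\|P\Phi\|\le1$, so
$$\nu|\langle\Phi,F'_j\Xi\rangle|\lesssim\nu^{-3/10}\log\nu+\|PF'_j\Xi\|.$$
For the first four vectors, the support conditions show that only $1_{|p_j|\ge\nu/8}\Psi$ contributes to $PF'_j\Xi$. Lemma 4.2 then gives the bound $O(\nu^{-2/5}\log\nu)$. The fifth vector has norm $O(\nu^{-1/2})$ by (2.2). For the sixth we use
$$\Big\|\int_{|k|>K}a^*(k)\Xi(k)\,dk\Big\|^2\le\int\|(N+1)^{1/2}\Xi(k)\|^2dk,\qquad\int e^{ikx_j}Pe^{-ikx_j}dk=\tfrac{4\pi}3\kappa^3 .$$
These yield
$$\|PF'_ja^*(B^2_j)\Psi\|^2\le\int|B^2(k)|^2\,\|Pe^{-ikx_j}F'_j(N+1)^{1/2}\Psi\|^2dk\lesssim\nu^{-3}\kappa^3=\nu^{-3/5}.$$
Because $3/10>2/7$, we have proved (4.3).

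The first bound in (4.2) follows at once. In particular $\|RF_j\Psi\|\lesssim\nu^{-2}$. Since also $\|\tilde HRF_j\Psi\|\lesssim1$, we get $\|\tilde H^{5/18}RF_j\Psi\|\lesssim\nu^{-13/9}$. The second bound now follows from
$$R^2F_j\Psi=(\nu^2+\nu)^{-1}(RF_j\Psi-Re),\qquad\|\tilde H^{5/18}R\|\le\nu^{5/18-1}.\qquad∎$$

In the massless case we need a version with the weights of Lemma 4.1.

**Lemma 4.4.** *Let $m=0$. Suppose that $[F]_\nu\lesssim1$ and $|F(y)|_{\mathfrak k}\le C_n\langle\tau\rangle^{-n}$ for all $n$. Then*
$$\big\|\langle\tau_j\rangle^2\langle\varphi_t\rangle^{5/9}R^2F_jH^{-1}\langle\tau_j\rangle^2\big\|\lesssim\nu^{-3-\delta/2}.$$

*Proof.* Let $A=\langle\varphi_t\rangle^{5/9}R^2F_jH^{-1}$. By (2.3) and operator monotonicity, $\langle\varphi_t\rangle^{5/9}H^{-5/18}$ is bounded uniformly in $t$. So $\|A\|\lesssim\nu^{-3-\delta}$ by Lemma 4.3.

We next use the argument of Combes and Thomas [4]. Let $\theta(x)$ be real, bounded and Lipschitz with $|\nabla\theta|\le1/2$. From (2.1) and $H\ge1$, in the sense of forms,
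$$\mathrm{Re}\langle e^\theta X,He^{-\theta}X\rangle=\langle X,HX\rangle-\big\||\nabla\theta|X\big\|^2\ge\tfrac12\langle X,HX\rangle .$$
Therefore $\|H^{1/2}e^\theta(H+\mu)^{-1}e^{-\theta}\|\le2$ for all $\mu\ge0$. Apply this to truncations of $\theta=\pm n\log(2n+|\tau_j|)$. Moving the weights through the three resolvents onto $F_j$, we find
$$\|\langle\tau_j\rangle^nA\langle\tau_j\rangle^n\|\le C_n' .$$
The three lines theorem now bounds $\|\langle\tau_j\rangle^2A\langle\tau_j\rangle^2\|$ by a constant times $\nu^{-(3+\delta)(1-2/n)}$. Choose $n$ large. ∎

### 4.3 Oscillating Potentials

Let $u_\nu=\nu F_\nu$ be real Gaussian random functions on $\mathbb R^4$ whose realisations are smooth with bounded derivatives. They need not be centred, so deterministic functions are allowed. We regard $F_\nu(t,\cdot)$ as a function with values in $\mathfrak k=L^2(\mathbb P)$ and put $F^{(l)}=\nu^{-l}\partial_t^lF_\nu$.

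Fix a real even $\zeta\in C_c^\infty(\mathbb R^{3M})$ that equals one on the unit ball. Let $\Pi_\nu=\zeta(\nu^{-3/4}p)$, acting on functions of $x$ by convolution.

**Condition 4.5.** The following statements hold, the first two for $l=0,1,2$.

1. $[F^{(l)}(t,\cdot)]_\nu\lesssim\langle t\rangle^{-1}$.
2. One of two alternatives holds:
   - (a) $u_\nu\in\mathcal L$ almost surely, and $\int[F^{(l)}(t,\cdot)]_\nu\,dt\lesssim\log\nu$;
   - (b) $m=0$, $u_\nu=u_{f_\nu}$ with $f_\nu\in\mathfrak h$ almost surely, and $|F^{(l)}|_{\mathfrak k}\le C_n\langle t\rangle^{-1}\langle\tau\rangle^{-n}$ for all $n$.
3. There is a real $w\in\mathcal L$ such that $\Pi_\nu\big(\rho(F_\nu)^2\big)\to\rho(w)$ in $L^2(\mathbb P)$ at almost every $(t,x)$.

**Proposition 4.6.** *If Condition 4.5 holds, then $\mathbb E\|S[u_\nu]\Psi-S[-w]\Psi\|\to0$ for every $\Psi\in\mathcal H$.*

*Proof.* Suppose first that $\Psi$ has bounded energy. Constants may depend on $\Psi$. We write $\|X\|_2=(\mathbb E\|X\|^2)^{1/2}$.

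*Step 1: an approximate solution.* Put
$$\mathsf u=\rho(u_\nu(t,\cdot)),\qquad Q=\nu^{-2}\mathsf u^2,\qquad Z=Q-\Pi_\nu Q,\qquad D=\nu+i\partial_t,$$
and define
$$\Psi^\nu(t)=\Psi_t-(R+R^2D)(\mathsf u\Psi_t)+RZ\Psi_t .$$
The resolvents ensure that $\Psi^\nu(t)\in D(H)$. Since $H-i\partial_t=R^{-1}-D$, we have
$$(H+\mathsf u-i\partial_t)\Psi^\nu(t)=-\rho(w)\Psi_t+r_1+r_2,\tag{4.4}$$
where $r_1=R^2D^2(\mathsf u\Psi_t)$ and
$$r_2=\mathsf u\,(\nu^{-2}-R-R^2D)(\mathsf u\Psi_t)-RD(Z\Psi_t)+\mathsf uRZ\Psi_t+\big(\rho(w)-\Pi_\nu Q\big)\Psi_t .$$

*Step 2: the error $r_2$.* On Hilbert space valued Gaussian polynomials of degree at most two, the $L^4(\mathbb P)$ and $L^2(\mathbb P)$ norms are equivalent. Applying this at each $x$, we get
$$\|\mathsf uX\|_2\lesssim\nu\langle t\rangle^{-1}\|X\|_2$$
for every such polynomial $X$. By Lemma 4.3, the first term of $r_2$ is therefore $O(\nu^{-\delta}\langle t\rangle^{-2})$.

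The functions $Z$ and $\nu^{-1}\partial_tZ$ are $O(\langle t\rangle^{-2})$ in $\mathfrak k$, uniformly in $x$. Their Fourier transforms vanish for $|p|<\nu^{3/4}$. Conjugate with $U$ and split the vector on which they act at $|p|=\nu^{3/4}/2$. The part above this value has norm $O(\nu^{-3/4})$. The part below it is mapped into $|p|\ge\nu^{3/4}/2$, where the resolvent has norm $O(\nu^{-1/2-3/4})$. Hence
$$\nu\|RZ\Psi_t\|_2+\|RD(Z\Psi_t)\|_2\lesssim\nu^{-1/4}\langle t\rangle^{-2}.$$
This controls the second and third terms. The last term is handled by Condition 4.5(3) and dominated convergence. Altogether,
$$\int\|r_2\|_2\,dt\to0,\qquad\|\Psi^\nu(t)-\Psi_t\|_2\lesssim\nu^{-1}\langle t\rangle^{-1}.\tag{4.5}$$

*Step 3: the error $r_1$.* Write $Y_\nu(t)=Y_{u_\nu}(\infty,t)$. We claim that
$$\mathbb E\sup_{s<s'}\Big\|\int_s^{s'}Y_\nu(t)e^{itH}r_1\,dt\Big\|\to0.\tag{4.6}$$
The vector $r_1$ is a fixed linear combination of terms
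$$r=\nu^3R^2F^{(l)}_j\Psi'_t,\qquad\Psi'=(H/\nu)^{l'}\Psi,\qquad l+l'\le2 .$$
In case (a), Lemma 4.3 gives $\int\|r\|_2\,dt\lesssim\nu^{-\delta}\log\nu$, which suffices.

In case (b), (2.4) shows that for every $X\in\mathcal H$,
$$e^{-itH}Y_\nu(t)^*X=W(e^{-it\omega}f_\nu)^*\,e^{-itH}\,W_+(f_\nu)X .$$
The Weyl operator on the left of this product shifts $\varphi_t$ by a constant independent of $t$. The second estimate in (4.1) and duality therefore give, for each realisation,
$$\Big\|\int_s^{s'}Y_\nu(t)e^{itH}r\,dt\Big\|^2\lesssim\int\|\sigma_j^{-1}\langle\varphi_t\rangle^{5/9}r\|^2dt,$$
with a deterministic constant. Apply Lemma 4.4 to $\langle t\rangle F^{(l)}$, and then the first estimate in (4.1). The expectation of the right side is bounded by a constant times
$$\nu^{-\delta}\int\|\sigma_jH\Psi'_t\|^2dt\lesssim\nu^{-\delta}.$$
This proves (4.6).

*Step 4: the limit.* The derivative of $Y_\nu(t)e^{itH}\Psi^\nu(t)$ is $iY_\nu(t)e^{itH}$ applied to (4.4). Integrating from $s$ to $\infty$ and using (4.5) and (4.6), we get
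$$\sup_s\,\mathbb E\Big\|Y_\nu(s)\Psi-\Psi-i\int_s^\infty Y_\nu(t)J_t(w)\Psi\,dt\Big\|\to0 .$$
The supremum includes $s=-\infty$. All operators here are uniformly bounded, so the statement extends to every $\Psi\in\mathcal H$.

The operator $Y(s)=Y_{-w}(\infty,s)$ satisfies the same integral equation without error. Let
$$\varepsilon(s,\Psi)=\limsup_\nu\mathbb E\|(Y_\nu(s)-Y(s))\Psi\|\le2\|\Psi\|.$$
Fatou's lemma gives $\varepsilon(s,\Psi)\le\int_s^\infty\varepsilon(t,J_t(w)\Psi)\,dt$. By induction,
$$\varepsilon(s,\Psi)\le\frac{2\|\Psi\|}{n!}\Big(\int_s^\infty\|J_t(w)\|\,dt\Big)^n$$
for every $n$. Hence $\varepsilon(-\infty,\Psi)=0$. ∎

### 4.4 External Potentials: Proof of Proposition 3.2

We apply Proposition 4.6 twice. The first application is to random superpositions of spherical waves.

Let $\beta\in C_c^\infty(\mathbb R)$ be even and nonnegative. Set
$$b(r)=\int\beta(\kappa)e^{i\kappa r}d\kappa,\qquad w_\beta(t,y)=\frac{b(|y|-t)^2+b(|y|+t)^2}{2|y|^2}.$$
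If $\chi$ is bounded and supported in a fixed cube, then $|\chi*w_\beta|\lesssim\langle t\rangle^{-2}\sup|\chi|$. The norm of $\mathcal L$ is translation invariant, so a partition of unity shows that $\chi\mapsto\chi*w_\beta$ is continuous from the Schwartz space to $\mathcal L$.

**Lemma 4.7.** *Let $\chi\in C_c^\infty(\mathbb R^4)$ be nonnegative. There are centred Gaussian random functions $f_\nu\in\mathfrak h$ such that, for all $\Psi\in\mathcal H$,*
$$\mathbb E\big\|W_+(f_\nu)^*W_-(f_\nu)\Psi-S[-\chi*w_\beta]\Psi\big\|\to0 .$$

*Proof.* Let $\xi$ be standard complex white noise on $\mathbb R^4$, and define
$$f_\nu(k)=\frac{\nu\,\beta(|k|-\nu)}{4\pi|k|\,v(k)}\int e^{i(\omega(k)s-kz)}\chi(s,z)^{1/2}\,d\xi(s,z).$$
Almost surely $\chi^{1/2}\xi$ is a distribution of compact support, so $f_\nu\in\mathfrak h$. We verify Condition 4.5 for $u_\nu=u_{f_\nu}$ and $w=\chi*w_\beta$.

Integration over the directions of $k$ gives
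$$F_\nu(t,y)=-2\,\mathrm{Im}\int\psi_\nu(t-s,|y-z|)\,\chi(s,z)^{1/2}d\xi(s,z),$$
where
$$\psi_\nu(t,r)=e^{-i\nu t}\,\frac{e^{i\nu r}b_\nu(t,r)-e^{-i\nu r}b_\nu(t,-r)}{2ir},\qquad b_\nu(t,r)=\int\beta(\kappa)e^{i\kappa r-i(\omega(\nu+\kappa)-\nu)t}d\kappa .$$
With $r=|y-z|$ and $r'=|y'-z|$, the covariance at time $t$ is
$$C_\nu(y,y')=2\,\mathrm{Re}\int\psi_\nu(t-s,r)\overline{\psi_\nu(t-s,r')}\,\chi(s,z)\,ds\,dz .\tag{4.7}$$

*Decay.* If $m=0$, then $b_\nu(t,r)=b(r-t)$. Since $r^{-2}$ is locally integrable, (4.7) gives $|F_\nu|_{\mathfrak k}\le C_n\langle y\rangle^{-1}\langle\tau\rangle^{-n}$ for all $n$. As $\langle t\rangle\lesssim\langle y\rangle\langle\tau\rangle$, this is the bound in alternative (b).

If $m>0$, then $\omega'\ge3/4$ and $\omega''\gtrsim\nu^{-3}$ on the relevant interval. Integration by parts gives $|b_\nu(t,r)|\lesssim\langle t\rangle^{-2}$ for $|r|\le|t|/2$. Van der Corput's lemma gives $|b_\nu|\lesssim\min(1,(\nu^3/|t|)^{1/2})$ everywhere. Thus
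$$\sup_y|F_\nu(t,y)|_{\mathfrak k}\lesssim\langle t\rangle^{-1}\min\big(1,(\nu^3/|t|)^{1/2}\big).$$
The integral of the right side is $O(\log\nu)$, and $u_\nu\in\mathcal L$ by (2.5).

The operators $\nu^{-1}\partial_t$ and $\nu^{-1}(\Delta+\nu^2)$ multiply $\beta$ by functions that are uniformly bounded with all their derivatives on its support. So the same estimates hold after applying them. This proves parts 1 and 2 of the condition.

*Averaging.* Fix $t$ and let $y,y'$ range over a bounded set. We claim that, uniformly,
$$C_\nu(y,y)\to w(t,y),\qquad C_\nu(y,y')\to0\quad\text{as }\nu|y-y'|\to\infty.\tag{4.8}$$
The integrand in (4.7) is a sum of four terms with phases $\nu(\pm r\pm r')$. The amplitudes $b_\nu(t,r)$ converge to $b(r-t)$ locally uniformly with all derivatives.

Remove smoothly a tube of radius $\epsilon$ around a line through $y$ and $y'$. By the Cauchy–Schwarz inequality, its contribution is $O(\epsilon)$. On the rest of the support,
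$$|\nabla_z(r+r')|\ge c_\epsilon,\qquad|\nabla_z(r-r')|\ge c_\epsilon|y-y'|,\qquad|\nabla_z^2(r-r')|\le C_\epsilon|y-y'| .$$
One integration by parts bounds the terms with phase $\pm\nu(r+r')$ by $C_\epsilon/\nu$. If $y\neq y'$, it bounds the other two by $C_\epsilon/(\nu|y-y'|)$. If $y=y'$, those two do not oscillate, and they converge to $w(t,y)$. Letting $\epsilon\to0$ proves (4.8).

For $Q=\rho(F_\nu)^2$, Wick's rule gives
$$\mathbb E\,Q(x)=\sum_{i,j}C_\nu(x_i,x_j),\qquad\mathrm{Cov}(Q(x),Q(x'))=2\Big(\sum_{i,j}C_\nu(x_i,x'_j)\Big)^2 .$$
The value $\Pi_\nu Q(x)$ is the integral of $Q(x-\nu^{-3/4}a)$ against a fixed Schwartz function of $a$ with integral one. Suppose the points $x_j$ are distinct. Since $C_\nu$ is uniformly bounded, (4.8) and dominated convergence show that the mean of $\Pi_\nu Q(x)$ tends to $\sum_jw(t,x_j)$ and its variance tends to zero. This is part 3 of the condition. ∎

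The second application passes from these averaged intensities to local potentials.

**Lemma 4.8.** *Let $\mathcal S\subset\mathcal B(\mathcal H)$ be a strongly closed linear subspace that contains $S[-\chi*w_\beta]$ for all $\beta$ and $\chi$ as above. Then $\mathcal S$ contains $S[w]$ for every real $w\in C_c^\infty(\mathbb R^4)$. It also contains all products*
$$J_{t_n}(F_n)\cdots J_{t_1}(F_1),\qquad t_n>\dots>t_1,\quad F_1,\dots,F_n\in C_c^\infty(\mathbb R^3).\tag{4.9}$$

*Proof.* Let $\chi\in C_c^\infty(\mathbb R^4)$ be real, and choose $\chi_0\in C_c^\infty(\mathbb R^4)$ with $\chi_0\ge|\chi|$. The entire function
$$\lambda\mapsto S[(\chi-\lambda\chi_0)*w_\beta]$$
takes values in $\mathcal S$ for real $\lambda\ge1$, and hence for $\lambda=0$. By continuity, $S[\chi*w_\beta]\in\mathcal S$ for every real Schwartz function $\chi$.

We can write
$$w_\beta(t,y)=\frac12\int b(t-s)^2\int_{S^2}\delta(y-se)\,de\,ds .$$
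Its Fourier transform in time and space is therefore
$$\widehat{w_\beta}(\lambda,q)=4\pi^3\,(\beta*\beta)(\lambda)\,\frac{1_{|\lambda|<|q|}}{|q|}.$$
For a suitable $\beta$, this is smooth and positive near any prescribed compact subset of the spacelike region $|\lambda|<|q|$. Dividing by it, we see that $S[u]\in\mathcal S$ for every real Schwartz function $u$ whose Fourier transform has compact support in that region.

Let $a(t,y)$ be any real Schwartz function with compactly supported Fourier transform, and let $e$ be a unit vector. For large $\nu$, the function
$$u_\nu(t,y)=\sqrt2\,\nu\,a(t,y)\cos(\nu\,e\cdot y)$$
has spacelike spectrum, so $S[u_\nu]\in\mathcal S$. It satisfies Condition 4.5 with alternative (a). Indeed, $\Pi_\nu(\rho(F_\nu)^2)=\rho(a^2)$ for large $\nu$, since all other terms have wave numbers of order $\nu$. Proposition 4.6 gives $S[-a^2]\in\mathcal S$.

Every nonnegative $w\in C_c^\infty(\mathbb R^4)$ is a limit in $\mathcal L$ of such squares: convolve $\sqrt w$ with mollifiers whose Fourier transforms have compact support. So $S[-w]\in\mathcal S$. The sign condition is removed by analytic continuation, as in the first paragraph.

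Finally take $w=\sum_i\lambda_i\theta_i(t)F_i(y)$, with real $F_i$ and with $\theta_i$ approximating the Dirac measure at $t_i$. Differentiate $S[w]$ once in each $\lambda_i$ at zero, and let the supports of the $\theta_i$ shrink. The strong limit is $(-i)^n$ times (4.9). ∎

*Proof of Proposition 3.2.* By Lemma 4.7, the strongly closed span of the operators $W_+(f)^*W_-(f)$ satisfies the hypothesis of Lemma 4.8. ∎

### 4.5 Irreducibility: Proof of Theorem 3.3

Let $\mathcal M$ be the von Neumann algebra generated by the $J_t(F)$, with $t\in\mathbb R$ and $F\in C_c^\infty(\mathbb R^3)$. By strong limits, it contains $J_t(F)$ for all bounded continuous $F$. It therefore contains every $Y_u(t,s)$, and by (2.4)
$$W_t(f)^*W_-(f)\in\mathcal M,\qquad W_+(f)^*W_-(f)\in\mathcal M.\tag{4.10}$$

**Lemma 4.9.** *The algebras $\mathcal M$ and $\mathcal A_-$ together generate $\mathcal B(\mathcal H)$.*

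*Proof.* Let $\mathcal C$ be the commutant of $\mathcal M\cup\mathcal A_-$. By (4.10) with $t=0$, its elements commute with all $W(f)$, and hence with $1\otimes\mathcal B(\mathcal F)$. They also commute with all $\rho(F)$. Countably many of these functions separate unordered configurations, so they generate the bounded symmetric functions of $x$. That algebra is maximal abelian on the particle space. Thus $\mathcal C$ consists of multiplication operators by scalar functions of $x$.

The algebra $\mathcal C$ is invariant under the time evolution. A standard consequence of the spectrum condition (cf. [3]) is that an abelian algebra with this property is pointwise invariant. To see it, let $X\in\mathcal C$ and
$$X_\theta=\int\theta(t)e^{itH}Xe^{-itH}dt,$$
where $\hat\theta$ is smooth and compactly supported in one of the two open half-lines. Either $X_\theta$ or $X_\theta^*$ lowers the energy by at least a fixed positive amount. Some power of this operator therefore annihilates any given vector of bounded energy. As it is normal, it vanishes. The matrix elements of $e^{itH}Xe^{-itH}$ are thus bounded functions with Fourier support in $\{0\}$, so they are constant.

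Let $1_E$ be a projection in $\mathcal C$. It commutes with $H$ and with $U$, so it preserves $\mathcal Q$. Take a configuration of distinct points and a test function of the correct symmetry that equals one near it. Applying $1_E$ to the product of this function with the vacuum shows that $1_E$ is locally in the Sobolev space $H^1$. A characteristic function with this property is locally constant almost everywhere. The configurations of distinct points in $\mathbb R^3$ form a connected set of full measure. So $1_E$ is $0$ or $1$, and $\mathcal C=\mathbb C1$. ∎

*Proof of Theorem 3.3.* By Lemmas 4.7 and 4.8, the algebra generated by $\mathcal A_+$ and $\mathcal A_-$ contains $\mathcal M$. The first statement follows from Lemma 4.9.

Suppose that an outgoing channel $\mathcal K_+$ is orthogonal to an incoming channel $\mathcal K_-$. Let $\Phi\in\mathcal K_+$, and let $\Psi\in\mathcal K_-$ have bounded energy. Then $\langle\Phi,W_+(f)^*W_-(f)\Psi\rangle=0$ for all $f\in\mathfrak h$. By Lemmas 4.7 and 4.8,
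$$\langle\Phi,J_{t_n}(F_n)\cdots J_{t_1}(F_1)\Psi\rangle=0\qquad\text{for }t_n>\dots>t_1 .\tag{4.11}$$

We remove the ordering by the argument of Reeh and Schlieder [20]. Put $s_n=-t_n$ and $s_i=t_{i+1}-t_i$ for $i<n$. The left side of (4.11) becomes
$$\big\langle\Phi,e^{-is_nH}\rho(F_n)\cdots e^{-is_1H}\rho(F_1)\,e^{i(s_1+\dots+s_n)H}\Psi\big\rangle .$$
Since $H\geq 1$ and $\Psi$ has bounded energy, this function is holomorphic when all $\mathrm{Im}\,s_i<0$, and continuous up to the boundary. It vanishes on an open subset of $\mathbb R^n$, and hence identically. Vectors of bounded energy are dense in $\mathcal K_-$. Therefore $\mathcal K_+$ is orthogonal to the closed span $\mathcal K$ of $\mathcal M\mathcal K_-$.

The operator $W_t(f)$ commutes with $J_t(F)$. Together with (4.10), this shows that conjugation by $W_-(f)$ maps $\mathcal M$ to itself. So $\mathcal K$ is invariant under both $\mathcal M$ and $\mathcal A_-$. It is nonzero, and Lemma 4.9 gives $\mathcal K=\mathcal H$. This contradicts $\mathcal K_+\ne\{0\}$. ∎

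*Proof of Corollary 3.4.* The orthogonal complement of a channel is either zero or a channel of the same kind. The first statement thus follows from Theorem 3.3. For the second, note that $\mathcal W_+^*\mathcal W_-$ is unitary exactly when the two ranges coincide. ∎

*Proof of Corollary 3.5.* Such an operator would satisfy $\Gamma S[u_f]=S[u_{-f}]\Gamma$. In Lemma 4.7, $f_\nu$ and $-f_\nu$ have the same law, so $\Gamma$ commutes with every $S[-\chi*w_\beta]$. By Lemma 4.8, applied to the commutant of $\Gamma$, it commutes with $\mathcal M$. Then (4.10) gives $S[u_f]=S[u_{-f}]$, which is the identity $W_+(2f)=W_-(2f)$.

Hence $S[u_f]=1$ for all $f\in\mathfrak h$. Lemmas 4.7 and 4.8 would then make every $\rho(F)$ a multiple of the identity, which is false. ∎

## 5 Concluding Remarks

Two features of the model are essential. The first is the recoil of the particles, which produces the effective potential $-w$ in Proposition 4.6. For a fixed source the incoming and outgoing fields coincide, and Corollary 3.5 fails. The second, used only for $m=0$, is that all particles couple to the field with the same sign. This turns the positive solution $u_0$ into a propagation estimate that holds at every energy.

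For massive bosons, what remains of the problem of asymptotic completeness is the conservation of probability in one incoming channel. In the translation invariant case one has to exclude, for instance, that a particle and several bosons keep colliding forever. Corollary 3.4 shows that such behaviour cannot be confined to exceptional initial data. If any state fails to dissolve, then some collision of bosons with a particle on its lowest mass shell fails to do so with positive probability. For massless bosons one must in addition identify the infrared representation of the asymptotic fields. Our results hold whatever that representation is.
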